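\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\LCT}{LCT}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\e}{\epsilon}

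\begin{document}
\title[Optimal gaps for log canonical thresholds]
{Optimal gaps for log canonical thresholds,\\ uniformly in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer $q\geq 10^{40}$ we determine, in all dimensions, the largest log
canonical threshold less than $1/q$, and we give a sharp bound for the denominators of
the nearby thresholds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\C$. By the Lefschetz principle, the results of this section then
hold over any algebraically closed field of characteristic zero.

For a log canonical pair $(X,\Delta)$ and an $\mathbb R$-Cartier divisor $M\geq 0$, let
$\lct(X,\Delta;M)$ be the largest $t$ for which $(X,\Delta+tM)$ is log canonical. Let
$\LCT_n(I,J)$ be the set of these numbers when $\dim X=n$ and the coefficients of
$\Delta$ and $M$ lie in $I$ and $J$. Hacon, M\textsuperscript{c}Kernan and Xu
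\cite[1.1]{HMX} proved that $\LCT_n(I,J)$ satisfies the ascending chain condition if $I$
and $J$ satisfy the descending chain condition. So immediately to the left of any number
there is an interval with no thresholds. Their proof does not tell us how long it is.

For a positive integer $q$ put
\[
I_q=\Big\{\,1-\frac i{qr}\ \Big|\ i\in\Z,\ 0\leq i\leq q,\ r\in\N\,\Big\},
\qquad u_0=q,\qquad u_{n+1}=u_n(u_n+1).
\]
The set $I_q$ contains the standard coefficients and all multiples of $1/q$ in $[0,1]$.
The polynomial $z_0^{u_0+1}+\dots+z_{n-1}^{u_{n-1}+1}$ on $\C^n$ has threshold
\[
c_n=\sum_{i=0}^{n-1}\frac1{u_i+1}=\frac1q-\frac1{u_n}.
\]

\begin{theorem}[Optimal gap]\label{t_gap}
Let $q\geq 10^{40}$. For every positive integer $n$, the largest element of
$\LCT_n(I_q,\N)$ less than $1/q$ is $c_n$.

More generally, if $p\in\N$ and $c\in\LCT_n(I_q,\N)$ is less than $p/q$, then
$p/q-c\geq p/u_n$.
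\end{theorem}

There is no restriction on the singularities of $X$, and the bound on $q$ does not depend
on $n$. For $q=1$ the first statement is a conjecture of Koll\'ar, who proved it for
$n\leq3$, see \cite{K94} and \cite[\S8]{K97}. Thus Theorem~\ref{t_gap} proves the analogue
of his conjecture at $1/q$, in all dimensions at once, for all but finitely many $q$.
Gaps for surfaces were computed by Liu and Shokurov \cite{LS} and, for hyperstandard
coefficients, by He and Shokurov \cite{HS}. In higher dimensions the numbers $u_n$ are
known to govern extremal problems for unit fractions, lattice simplices and toric
varieties, \cite{Cu}, \cite{AKN}, \cite{Am}.

The gap is a consequence of a bound on denominators.

\begin{theorem}\label{t_den}
Let $q\geq10^{40}$ and $n\geq2$. If $c\in\LCT_n(I_q,\N)$ and $c_{n-1}<c<1/q$, then $Nc$ is
an integer for some positive multiple $N$ of $q$ with
\[
N\leq \frac{u_{n-1}}{c-c_{n-1}}.
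\]
\end{theorem}

Equality is forced for $c=c_{n-1}+1/a$, whenever $a>u_{n-1}$ is coprime to $u_{n-1}$.
A qualitative result on the way thresholds approach an accumulation point is due to Liu,
Meng and Xie \cite{LMX}. There is also a global statement, which refines
\cite[1.5]{HMX} near the coefficient one.

\begin{theorem}\label{t_cy}
Let $q\geq10^{40}$. Let $(X,\Delta)$ be a projective kawamata log terminal pair of
dimension $n$, with coefficients in $I_q$, such that $K_X+\Delta\equiv0$. Then every
divisor over $X$ has log discrepancy at least $1/u_n$.
\end{theorem}

This is attained by $n+2$ general hyperplanes in $\PP^n$, with coefficients $1/q$,
$1-1/u_n$ and $1-1/(u_i+1)$ for $0\leq i<n$.

I expect Theorem~\ref{t_gap} to hold for every $q$, but I have not proved this. In
particular Koll\'ar's conjecture itself is not settled here. For arbitrary $q$ we obtain
the following.

\begin{corollary}\label{c_all}
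Let $n$, $p$ and $q$ be positive integers. If $c\in\LCT_n(I_q,\N)$ is less than $p/q$,
then
\[
p/q-c>(q+10^{40})^{-2^n}.
\]
\end{corollary}

As $u_n\geq q^{2^n}$, this would be false with $q$ in place of $q+10^{40}$.

\section{Description of the proof}

From now on $q\geq10^{40}$. We write lc, klt, plt and dlt for the usual classes of
singularities.

An \emph{orbifold structure} on a normal variety $S$ is a divisor
$\Delta=\sum(1-1/r_P)P$ with $r_P\in\N$. An \emph{orbifold divisor} is an integral
combination of the divisors $P/r_P$. The group of orbifold divisors modulo principal
divisors is denoted $\Cl(S,\Delta)$.

\begin{definition}
A \textbf{triple} $(S,B,M)$ is given by an orbifold structure $\Delta$ on $S$ and
orbifold divisors $0\leq M\leq D$, where $B=\Delta+D/q$ and both $K_S+B$ and $M$ are
$\Q$-Cartier. It is \textbf{reduced} if $qM\leq D$. Its \textbf{level} is $\dim S$ if it
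is reduced and $\dim S+1$ otherwise.

The triple \textbf{has gap} $\e\in(0,1/q)$ if $S$ is projective, $M\neq0$,
$(S,B-\e M)$ is lc and $K_S+B\equiv\e M$. It is \textbf{Fano} if, in addition, $S$ is
$\Q$-factorial of Picard number one, $(S,B)$ is lc and $(S,B-\e M)$ is klt.

Let $\iota(M)$ be the order of the torsion subgroup of $\Cl(S,\Delta)/\Z M$. The
\textbf{index} of the triple is $N=q\,\iota(M)$.
\end{definition}

A boundary has the form $\Delta+D/q$ exactly when its coefficients lie in $I_q$. The basic
reduced triple is $(S,B,E)$, where $E$ is a component of $B$ of coefficient one.

\begin{theorema}[Gaps]\label{A}
If a triple of level at most $n$ has gap $\e$, then $\e\geq1/u_n$.
\end{theorema}

\begin{theorema}[Indices]\label{B}
Let $(S,B,M)$ be a Fano triple with gap $\e$ and index $N$. Suppose either that
$\dim S=n-1$, or that the triple is reduced, $\dim S=n$ and the support of $M$ is
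irreducible. Then
\[
N(1-u_{n-1}\e)\leq u_{n-1}^2.
\]
\end{theorema}

We write $\sigma(P)$ for the Seshadri constant of a nef divisor $P$ at a very general
point. The numbers $m_n\geq u_n$ are defined in \S\ref{s_const}.

\begin{theorema}[Seshadri constants]\label{C}
Let $(S,B)$ be a projective lc pair of dimension $n-1$, with coefficients in $I_q$, such
that $K_S+B$ is big. If $P$ is nef and $P-(K_S+B)$ is pseudo-effective, then
$\sigma(P)\geq1/m_n$.
\end{theorema}

\begin{theorema}[Singular divisors of small degree]\label{D}
Let $(S,B,E)$ be a Fano triple of dimension $n\geq2$, where $E$ is a prime divisor not in
the support of $\Delta$, $B=\Delta+E+D'/q$, $D'\geq0$ and $E-D'$ is nef. Suppose that its
gap is less than $1/u_{n-1}$ and its index is greater than $u_{n-1}^2$.

Then there is a $\Q$-divisor $0\leq G\equiv\alpha E$, with $\alpha<1/(8nu_{n-2})$, such
that $(S,\Delta+G)$ is not klt.
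\end{theorema}

We prove these together by induction on $n$. Theorems~\ref{A}$_0$ and \ref{C}$_1$ are
vacuous. Assuming all four theorems for smaller values of $n$, we show:
\begin{itemize}
\item Theorem~\ref{D}$_n$ holds, Lemma~\ref{l_D}.
\item Theorem~\ref{D}$_n$ implies Theorem~\ref{B}$_n$, Lemma~\ref{l_B}.
\item Theorem~\ref{B}$_n$ implies Theorem~\ref{A}$_n$, Lemma~\ref{l_A}.
\item Theorem~\ref{A}$_n$ implies Theorem~\ref{C}$_n$, Lemma~\ref{l_C}.
\end{itemize}

\subsection{Sketch of the proof}

The passage from thresholds to numerically trivial pairs on varieties of Picard number
one is due to Shokurov, and we follow \cite[\S5]{HMX}. After taking a cone we have a Fano
triple $(S,B,E)$.

Suppose that we have a very singular divisor of small degree. As in \cite{MP} and
\cite[6.1]{HMX}, we extract a log canonical place $F$ and run a minimal model program
(MMP). This exchanges one divisor $Z$ of $S$ for $F$, and ends with a variety $S''$ of
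Picard number one on which both $E$ and $F$ have coefficient one. The open sets
$S\setminus Z$ and $S''\setminus F$ have the same class group. On $S''$ we can bound its
order by adjunction, and on $S$ its order measures the degree of $Z$. For an optimal
choice of $F$, this comparison gives the recursion $u_n=u_{n-1}(u_{n-1}+1)$ exactly.

Only a rough estimate is needed to find the singular divisor. We obtain it on the cone
$X$ over $S$. A logarithmic Gauss map shows that the Seshadri constant of $S$ cannot be
much smaller than that of $X$, and this bounds the volume from below. On the other hand,
the volume is at most a constant times the product of the successive minima of Ambro and
Ito \cite{AI}. Subadjunction bounds all but the last of these, so that the last one is
large.

The rough estimate loses a factor $C^{2^n}$, where $C$ is an absolute constant. The exact
step tolerates a loss of about $q^{2^{n-2}}$. This is why one bound on $q$ works in every
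dimension.

\section{Preliminaries}

\subsection{Notation and conventions}

A Weil $\Q$-divisor is \emph{pseudo-effective} if its sum with any ample $\Q$-divisor is
$\Q$-linearly equivalent to an effective divisor. We write $G\preceq G'$ if $G'-G$ is
pseudo-effective. We use the results of \cite{BCHM} on minimal models, Mori fibre spaces
and extraction of divisors, dlt modifications \cite[3.3.1]{HMX}, and inversion of
adjunction \cite{Kk}, \cite[\S17]{K92}. When a divisor $P$ is added to a triple with
coefficient one, we take $r_P=1$, $\mult_PD=q$ and, unless we say otherwise,
$\mult_PM=0$.

If $S$ is $\Q$-factorial, of Fano type and of Picard number one, then $\Cl(S,\Delta)$ is
finitely generated of rank one. In this case $\iota(M)=|\Cl(S,\Delta)/\Z M|$ is
proportional to the degree of the ample orbifold divisor $M$. In particular, for a Fano
triple,
\begin{equation}\label{e_int}
N\e=\iota\big(q(K_S+B)\big)\in\N.
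\end{equation}

\subsection{Constants}\label{s_const}

Note that $u_n=q\prod_{i<n}(u_i+1)\geq q^{2^n}$. Put
\[
\gamma_0=\gamma_1=1,\qquad \gamma_n=(3n)^{4n}\gamma_1\cdots\gamma_{n-1}\quad(n\geq2),
\qquad m_n=\gamma_nu_n.
\]
Then $\log_{10}(\gamma_1\cdots\gamma_n)=2^n\sum_{j=2}^n2^{-j}\,4j\log_{10}(3j)<6.5\cdot2^n$.
For $n\geq2$ we also have $8n(2n+2)^{5n+5}<10^{3.5\cdot2^n}$. Hence
\begin{equation}\label{e_const}
8n(2n+2)^{5n+5}\gamma_1\cdots\gamma_n<10^{10\cdot 2^n}\leq u_{n-2}\qquad(n\geq2).
\end{equation}

\subsection{Seshadri constants}

For a nef $\Q$-divisor $P$ on a projective variety, $\sigma(P)$ is the infimum of
$P\cdot C/\mult_xC$ over the curves $C$ through a very general point $x$. It is $\infty$
on a point. It is unchanged by birational pullback and it is monotone for $\preceq$. The
corresponding infimum at any smooth point is at most $\sigma(P)$, \cite[5.1.11]{La}.

\begin{lemma}\label{l_div}
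Let $P$ be a nef $\Q$-divisor and $E$ a prime divisor on a normal projective variety. If
$\sigma(P|_E)\geq t$ and $tE\preceq P$, then $\sigma(P)\geq t$.
\end{lemma}
\begin{proof}
After adding a small ample divisor we have $P\sim_\Q t'E+G$, where $t'\geq t$ and
$G\geq0$ does not contain $E$. Let $x$ be a very general point of $E$. A curve $C$ through
$x$ either lies in $E$ or meets $t'E+G$ properly. In both cases
$P\cdot C\geq t\mult_xC$.
\end{proof}

Let $H$ be an ample $\Q$-divisor on a normal projective variety $W$ of dimension $n$, and
let $p\in W$ be very general. Let $\Bs_t$ be the intersection of the supports of all
$0\leq G\sim_\Q H$ with $\mult_pG>t$. The \emph{successive minima} of $H$ are
\[
\lambda_j=\inf\{\,t\mid\dim_p\Bs_t>j\,\},\qquad 0\leq j\leq n-1.
\]
Thus $\lambda_{n-1}$ is the supremum of the numbers $\mult_pG$. Ambro and Ito \cite{AI},
who number the minima in the opposite order, prove that
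\begin{equation}\label{e_AI}
\lambda_0=\sigma(H)\qquad\text{and}\qquad H^n\leq n!\,\lambda_0\lambda_1\cdots\lambda_{n-1}.
\end{equation}

\begin{lemma}\label{l_min}
Suppose that $0<\mu<\lambda_j-\lambda_{j-1}$. Then there is a subvariety $Z\ni p$ of
dimension $j$ with the following properties.
\begin{enumerate}
\item There is $0\leq G\sim_\Q sH$, with $s<n/\mu$, such that $(W,G)$ is lc at the generic
point of $Z$ and $Z$ is a non-klt centre.
\item If $x\in Z$ is general and $C\not\subset Z$ is a curve through $x$, then
$H\cdot C\geq\mu\mult_xC$.
\end{enumerate}
\end{lemma}
\begin{proof}
Pick $t$ with $\lambda_{j-1}<t<t+\mu<\lambda_j$. Let $Z$ be a $j$-dimensional component of
$\Bs_t$ through $p$. It is also a component of $\Bs_{t+\mu}$. By the differentiation lemma
\cite[2.3]{EKL}, \cite[1.3]{Na}, every $0\leq G\sim_\Q H$ with $\mult_pG>t+\mu$ has
$\mult_ZG\geq\mu$. So for some $l$ there is a linear system in $|lH|$ which has
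multiplicity at least $l\mu$ along $Z$, and whose base locus has $Z$ as a component. This
gives (2). The log canonical threshold of this system at the generic point of $Z$ is at
most $(n-j)/(l\mu)$, which gives (1).
\end{proof}

\subsection{Cones}\label{s_cones}

A \emph{cone of dimension} $n\geq2$ is given by a projective lc pair $(S,B)$ of dimension
$n-1$, an ample $\Q$-divisor $L$ and a positive number $\kappa\in\frac1q\Z$, such that
\[
B\geq\Delta_L\qquad\text{and}\qquad q(K_S+B)\sim q\kappa L.
\]
Here $\Delta_L$ is the orbifold structure given by the denominators of the coefficients of
$L$, and $\sim$ means that the difference is principal. Then $D=q(B-\Delta_L)$ is an
orbifold divisor for $\Delta_L$.

We recall the standard constructions, see \cite{De} and \cite[\S\S3.1, 9.3]{K13}. Let
$X=\Spec\bigoplus_{k\geq0}H^0(S,\lfloor kL\rfloor)$, with its $\Gm$-action. Invariant Weil
divisors on $X$ correspond to orbifold divisors on $(S,\Delta_L)$, and we use the same
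letter for both. Let $\bar X=X\cup S_\infty$ be the projective cone. The divisor
$S_\infty$ is ample and $S_\infty^n=L^{n-1}$. Let $Y\to\bar X$ be the weighted blow up of
the vertex, with exceptional divisor $S_0$ and projection $\pi\colon Y\to S$. Put
\[
\Gamma=S_\infty+D/q\ \text{ on $\bar X$},\qquad \Gamma_Y=S_0+S_\infty+D/q\ \text{ on $Y$}.
\]
Then $\pi^*L\sim S_\infty-S_0$, the pair $(Y,\Gamma_Y)$ is lc, and
$K_Y+\Gamma_Y=\pi^*(K_S+B)$. So there is a rational $q$-canonical form $\theta$ with
\begin{equation}\label{e_theta}
\tfrac1q\Div_Y\theta+\Gamma_Y=\kappa(S_\infty-S_0),\qquad
\tfrac1q\Div_{\bar X}\theta+\Gamma=\kappa S_\infty .
\end{equation}

Put $\sigma_X=\sigma(S_\infty)$. A general fibre of $\pi$ has degree one, and
$\pi^*L\preceq S_\infty$. Hence
\begin{equation}\label{e_up}
\sigma_X\geq\min(1,\sigma(L)).
\end{equation}

\section{Adjunction}

\begin{lemma}\label{l_adj}
Let $(S,B,M)$ be a triple such that $(S,B-tM)$ is lc for some $0\leq t<1/q$. Let $F$ be a
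component of $B$ of coefficient one, with $r_F=1$, which is not a component of $M$. Write
$(K_S+B)|_{F^\nu}=K_{F^\nu}+B_F$ on the normalisation.
\begin{enumerate}
\item $(F^\nu,B_F,M|_{F^\nu})$ is a triple, which is reduced if $(S,B,M)$ is reduced. In
particular its level is smaller.
\item Suppose that $S$ is $\Q$-factorial and of Fano type, of Picard number one and
dimension at least two, and that $(F^\nu,B_F-tM|_{F^\nu})$ is klt. Then restriction
$\Cl(S,\Delta)\to\Cl(F,\Delta_F)$ is injective, so that $\iota(M)\leq\iota(M|_F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be a prime divisor of $F^\nu$. We use the description of the different in
\cite[\S16]{K92}. If $(S,\Delta+F)$ is plt along $P$, then $S$ has a transversal cyclic
quotient singularity there, say of order $l$, and at most one component of $\Delta$ passes
through $P$, say of order $r$. The different of $\Delta$ has coefficient $1-1/(lr)$, and
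orbifold divisors restrict to multiples of $P/(lr)$. We set $r_P=lr$. Otherwise $P$ has
coefficient one in the different of $\Delta$, and neither $D-qF$ nor $M$ contains it. We
set $r_P=1$. This proves (1).

In (2), the pair $(S,\Delta+F)$ is plt near $F$. A class in the kernel is torsion, since
other classes are ample or anti-ample. A non-trivial torsion class defines a connected
cyclic cover of $S$, crepant for $K_S+\Delta+F$. The inverse image of $F$ is ample, hence
connected, and it is normal as the pair is plt. So it is irreducible. But if the class is
trivial on $F$, then the cover splits over the generic point of $F$.
\end{proof}

Now fix a cone as in \S\ref{s_cones}. Let $Z\subsetneq\bar X$ be a subvariety of dimension
$j\geq1$ which contains a very general point. We say that $Z$ has \emph{cost} $s$ if there
is a $\Q$-divisor $G\sim_\Q sS_\infty$ such that
\begin{itemize}
\item $\Gamma+G\geq S_\infty$, and $G$ is effective near $Z\cap X$, and
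\item $(\bar X,\Gamma+G)$ is lc at the generic point of $Z$, and $Z$ is a non-klt centre.
\end{itemize}

The subvariety $Z$ is a very general member of a covering family. Cut the base of the
family by general hyperplanes through the point $[Z]$, and resolve. We get a generically
finite morphism $h\colon\mathcal U\to Y$ from a smooth projective variety, and a fibration
of $\mathcal U$ with a very general fibre $U$ mapping birationally to $Z$. Put
\[
\Xi=-\tfrac1q\Div(h^*\theta)|_U,\qquad \Lambda=h^*S_\infty|_U,\qquad
\Xi_Y=\Xi+\kappa\, h^*(S_\infty-S_0)|_U.
\]
We may assume that the union of their supports has simple normal crossings. Then $q\Xi$ is
integral and $K_U+\Xi\sim_\Q0$. By \eqref{e_theta}, $\Xi_Y$ is the restriction of the
crepant pullback of $\Gamma_Y$, so its coefficients are at most one.

Define a boundary $B_U$ as follows. The components of $\Lambda$ have coefficient one. Any
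other prime divisor has its coefficient in $\Xi$, truncated to the interval $[0,1]$. Then
$qB_U$ is integral and $B_U\geq\Xi_Y$. Let $\nu\colon U\to Z^\nu$ be the map to the
normalisation. The next lemma is a variant of \cite[4.2]{HMX}.

\begin{lemma}\label{l_sub}
If $Z$ has cost $s$, then $\nu_*(K_U+B_U)\preceq(\kappa+s)\nu_*\Lambda$.
\end{lemma}
\begin{proof}
By tie breaking, which changes $s$ by an arbitrarily small amount, we may assume that
there is a unique non-klt place $F$ over the generic point of $Z$. Realise $F$ on a dlt
modification of $(\bar X,\Gamma+G)$, and let $K_F+\Phi$ be the pullback of
$K_{\bar X}+\Gamma+G$. Let $\Theta$ be the discriminant of $(F,\Phi)\to Z^\nu$. Its
coefficient along a prime divisor $P$ is one minus the log canonical threshold of the
pullback of $P$, over the generic point of $P$. Kawamata's subadjunction \cite{Ka},
\cite[8.6.1]{K07} says that
\[
K_{Z^\nu}+\Theta\preceq(K_{\bar X}+\Gamma+G)|_{Z^\nu}\sim_\Q(\kappa+s)\nu_*\Lambda .
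\]
It is enough to show that $\Theta\geq\nu_*B_U$.

As $\Phi\geq0$, we have $\Theta\geq0$. On the dlt modification, every divisor over
$S_\infty$ has coefficient at least one. So if $P$ lies over $S_\infty$, a divisor of $F$
which dominates $P$ has coefficient at least one in $\Phi$, and $\mult_P\Theta\geq1$.

Now let $P$ lie over $X$. The map $h$ is \'etale at the generic point of $U$, and it is
birational on $U$. So $\Theta$ may be computed from the crepant pullback of $\Gamma+G$ to
$\mathcal U$. Near the generic point of $P$ this pullback is
$-\frac1q\Div(h^*\theta)+h^*G$. The first summand is $\Q$-Cartier and does not contain
$U$, so it contributes $\Xi$ to the discriminant. The second is effective, so its
discriminant is effective. Thus $\mult_P\Theta\geq\mult_P\Xi$.
\end{proof}

This proof uses only the second equation of \eqref{e_theta} and the inequality
$\Gamma\geq S_\infty$. In \S\ref{s_D} we also apply it with a negative value of $\kappa$.

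\begin{lemma}\label{l_Z}
Assume Theorem~\ref{C}$_j$. If $Z$ has dimension $j$ and cost $s$, then
\[
1/\sigma(S_\infty|_Z)\leq m_j(3\kappa+2s).
\]
\end{lemma}
\begin{proof}
Put $H=K_U+B_U$. Then $H\sim_\Q\kappa\pi^*L|_U+(B_U-\Xi_Y)$.

\textbf{Step 1:} We find a component $E$ of $\Lambda$ and a decomposition $H\sim_\Q Q+R$,
where $Q$ is semiample, $Q|_E$ is big, and $R\geq0$ does not contain $E$.

If $Z$ is not $\Gm$-invariant, then $\pi^*L|_U$ is big, and so $H$ is big. Write
$H\sim_\Q Q_0+R_0$, with $Q_0$ ample and $R_0\geq0$. Let $t$ be maximal with
$R_0\geq t\Lambda$, and take $Q=Q_0+t\Lambda$ and $R=R_0-t\Lambda$.

If $Z$ is invariant, let $E$ be the divisor given by $Z\cap S_\infty$. The component of
$h^*S_\infty$ which contains $E$ dominates $S_\infty$, so that $\mult_E\Xi_Y=1$. Take
$Q=\kappa\pi^*L|_U$ and $R=B_U-\Xi_Y$.

\textbf{Step 2:} We find a nef divisor which is positive along $E$.

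Fix $\eta>0$ and a general ample $\Q$-divisor $A\preceq\eta\Lambda$. Let $V$ be a log
terminal model of $(U,B_U+A)$. By Step 1, $E$ is not contracted, and $K_V+B_V$ is big on
its image $E_V$. As $(V,B_V)$ is dlt, adjunction gives an lc pair on $E_V$ with
coefficients in $I_q$. Let $P$ be the pullback of the nef divisor $K_V+B_V+A_V$ to a
common resolution. Then $P\preceq H+A$, and $\sigma(P|_E)\geq1/m_j$ by
Theorem~\ref{C}$_j$.

\textbf{Step 3:} We find a nef divisor which is positive across $E$.

The coefficient of $E$ in the effective divisor $\kappa\Lambda+B_U-\Xi_Y$ is positive. It
equals $1-\mult_E\Xi$, and so it is at least $1/q$. Hence $H+\kappa\Lambda$ has an
effective representative which contains $E/q$. By Step 1 it has another which does not
contain $E$. Resolve the pencil spanned by multiples of these two. Its moving part gives a
nef $\Q$-divisor $P'$ with $E/q\leq P'\preceq H+\kappa\Lambda$.

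\textbf{Step 4:} We finish the proof.

By Lemma~\ref{l_div}, $\sigma(P+P')\geq1/m_j$. By Lemma~\ref{l_sub}, the pushforward to
$Z^\nu$ of
\[
(3\kappa+2s+2\eta)\Lambda-(P+P')
\]
is effective up to $\Q$-linear equivalence. This divisor is anti-nef over $Z^\nu$, so the
same is true of the divisor itself, by the negativity lemma. Now let $\eta$ tend to zero.
\end{proof}

\section{Global to local}

We will twice use the following observation. If $j$ and $k$ are positive integers, $\e>0$
and $k/q-\e j=1$, then $k\geq q+1$, and so
\begin{equation}\label{e_one}
\e\geq\frac1{u_1}\ \text{ if $j\leq k$},\qquad \e\geq\frac1{q+1}\ \text{ if $qj\leq k$}.
\end{equation}

\begin{lemma}\label{l_local}
Let $(S,B,M)$ be a triple, and let $\e$ be the least number such that $(S,B-\e M)$ is lc.
Suppose that $0<\e<1/u_1$, or that the triple is reduced and $0<\e<1/(q+1)$. Then there is
a triple of smaller dimension and smaller level which has gap $\e$.
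\end{lemma}
\begin{proof}
By \eqref{e_one}, no component of $M$ has coefficient one in $B-\e M$. Let $g$ be a dlt
modification of $(S,B-\e M)$, and let $M'$ be the strict transform of $M$. Some non-klt
centre lies in $M$, so the effective exceptional divisor $g^*M-M'$ is not zero. By the
negativity lemma, one of its components $F$ is covered by contracted curves on which $M'$
is positive. Apply Lemma~\ref{l_adj} to $F$, and restrict to a component of a general
fibre of $F\to g(F)$.
\end{proof}

\begin{lemma}\label{l_red}
Assume Theorem~\ref{A}$_{n-1}$. Let $(S,B,M)$ be a triple of level at most $n$, and put
$\delta=1/\max(u_{n-1},q+1)$.
\begin{enumerate}
\item If $(S,B-tM)$ is lc for some $0\leq t<\delta$, then $(S,B)$ is lc.
\item If the triple has gap $\e<1/u_{n-1}$, $(S,B)$ is lc and $M$ is ample, then
$(S,B-\e M)$ is klt.
\item If the triple has gap $\e<\delta$, then there is a Fano triple of the same dimension
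with the same gap, which is reduced if $(S,B,M)$ is reduced. If $M$ is ample, then its
index is at least the index of $(S,B,M)$.
\item If the triple is Fano and reduced, with gap $\e<1/((n+1)u_{n-1})$, then the support
of $M$ is irreducible.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) follows from Lemma~\ref{l_local}.

(2) Suppose not. No non-klt centre of $(S,B-\e M)$ lies in $M$, as $(S,B)$ is lc. So on a
dlt modification the strict transform of $M$ is big, and it has no component in common with
$P=\lfloor B-\e M\rfloor\neq0$. Run a $(K_S+B-\e M-P)$-MMP. On the general fibre $V$ of
the resulting Mori fibre space, both $P$ and $M$ are ample. If $\dim V\geq2$, then
adjunction to a component of $P$ contradicts Theorem~\ref{A}$_{n-1}$.

So $V=\PP^1$. Remove a point of $P$ from the boundary. What is left of $B-\e M$ has
degree one. Suppose that the triple is reduced. Then $M$ is supported at a single point,
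which has coefficient one in $B$. The rest of $B$ has degree $\e\deg M\in(0,1/q)$, which
is impossible. Suppose that the triple is not reduced, so that $n\geq2$. What is left of
$\Delta$ has degree less than one, so it consists of at most one point, say of order $r$.
Then $r\deg D/q-\e\, r\deg M=1$, which contradicts \eqref{e_one}.

(3) Pass to a dlt modification of $(S,B-\e M)$ and run a $(K_S+B-(\e+\eta)M)$-MMP, for
small $\eta>0$. It ends with a Mori fibre space on which $M$ is relatively ample. The base
is a point, by Theorem~\ref{A}$_{n-1}$ applied to the general fibre. By (1) and (2) the
new triple is Fano.

If $M$ is ample, then the dlt modification is small, by (1) and (2), and we have a
birational contraction. Pushforward is injective on the classes which are $\Q$-linearly
proportional to $M$. Indeed, a class in the kernel is torsion and is represented by a
divisor which is contracted, and a principal divisor which is contracted is zero. So the
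index does not decrease.

(4) The sum of the coefficients of $B-\e M$ is at most $n+1$, by \cite[18.24]{K92}. As
$M\leq\lfloor B\rfloor$, it follows that $M$ has at most $n+1$ components. If $E$ is one of
largest degree, then $K_S+B\equiv\e'E$ with $\e'\leq(n+1)\e<1/u_{n-1}$. By (2),
$(S,B-\e'E)$ is klt, so there is no other component.
\end{proof}

\begin{lemma}\label{l_psef}
Assume Theorem~\ref{A}$_i$ for $i\leq j$. Let $(S,B,M)$ be a triple of level at most $j$,
where $(S,B)$ is projective, lc and log smooth. Suppose that $K_S+B-\eta M$ is
pseudo-effective for some $0<\eta<1/q$. Then $M/u_j\preceq K_S+B$.

If moreover $\lfloor B-\eta M\rfloor$ supports a big divisor, then
$M/u_{j-1}\preceq K_S+B$.
\end{lemma}
\begin{proof}
Otherwise $K_S+B-tM$ is not pseudo-effective for some $t<1/u_j$, respectively
$t<1/u_{j-1}$. Run its MMP, and let $V$ be the general fibre of the resulting Mori fibre
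space. Then $M|_V$ is ample and $K_V+B_V\equiv\e M|_V$, where $\eta\leq\e<t$. The pair
$(V,B_V)$ is lc: this is clear for a curve, and otherwise it follows from
Lemma~\ref{l_red}(1). In the first case we contradict Theorem~\ref{A}$_j$. In the second
case $\lfloor B_V-\e M|_V\rfloor\neq0$, and we contradict Lemma~\ref{l_red}(2).
\end{proof}

\section{Lower bounds on the volume}

The Gauss map of a subvariety of an abelian variety is generically finite unless the
subvariety is stable under a subgroup of positive dimension, see \cite{Ra}. We use a
logarithmic version of this principle.

Fix a cone of dimension $n$. Let $A$ be a finite abelian group which acts on $X$, commutes
with $\Gm$, preserves $D$ and acts faithfully on $S$. Let $D_0$ be the orbifold divisor
which corresponds to the support of $D$ on $X$, and let $d\geq0$ satisfy $D_0\preceq dL$.

\begin{proposition}\label{p_gauss}
Put $T=d+(n+3)(\kappa+2n/\sigma_X)$. Then
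\[
\sigma(L)\geq1/T\qquad\text{and}\qquad L^{n-1}\geq|A|/T^{n-1}.
\]
Moreover $K_S+\Delta_L+(2n/\sigma_X)L$ is pseudo-effective.
\end{proposition}
\begin{proof}
It suffices to prove this with $2n/\sigma_X$ replaced by any larger rational number $s$.
Call $\phi\in\C(S)$ \emph{small} if it is $A$-invariant and its polar divisor is
$\preceq TL$. As $L$ is $\Q$-Cartier, the same inequality then holds on any model on which
$\phi$ is a morphism to $\PP^1$.

We will construct countably many small functions, such that on every curve through a very
general point of $S$ one of them is not constant. This gives $\sigma(L)\geq1/T$. It also
shows that there are $n-1$ algebraically independent small functions $\phi_i$.
Intersecting their fibres, we get
$(TL)^{n-1}\geq[\C(S):\C(\phi_1,\dots,\phi_{n-1})]\geq|A|$.

\textbf{Step 1:} We map $X$ to a torus.

On a log resolution of $\bar X$, the divisor $K+\lceil sS_\infty\rceil$ separates very
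general points, by Kawamata--Viehweg vanishing. Its sections are canonical forms on $X$
with a pole of order at most $\lceil s\rceil$ along $S_\infty$. The space of all such forms
has a basis $\omega_0,\dots,\omega_l$ of eigenvectors for $\Gm\times A$, of weights
$k_i<s$. The divisor of $\omega_i$ corresponds to an orbifold divisor
\[
0\leq G_i\sim K_S+\Delta_L+k_iL\preceq(\kappa+s)L.
\]
This proves the last statement. The functions $g_i=\omega_i/\omega_0$ map $X$ birationally
to a closed subvariety $X'\subset\Gm^l$, on which $\Gm\times A$ acts by translations.

We may assume that $\eta=d\log g_1\wedge\dots\wedge d\log g_n$ is not zero. Put
$G=G_0+\dots+G_n$. Suppose that $\phi$ is $A$-invariant, and that the poles of $\phi\eta$
on $X$ are bounded by $G+G'$, where $G'$ is one of the $G_k$ or $D_0$. Then the poles of
$\phi$ are bounded by
\[
\Div\eta+G+G'\sim K_S+\Delta_L+G+G'\preceq TL,
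\]
so that $\phi$ is small. In particular, if we write
\[
d\log g_k=\sum_{i=1}^n\phi_{ik}\,d\log g_i,
\]
then every $\phi_{ik}$ is small.

\textbf{Step 2:} We find a torus action.

Let $C\subset S$ be a curve through a very general point $p$, and let $\Sigma\subset X$ be
the surface over $C$. We may assume that every $\phi_{ik}$ is constant on $C$. Let $v$ be
a divisorial valuation of $\C(\Sigma)$. Taking residues gives
$v(g_k)=\sum_i\phi_{ik}(p)v(g_i)$. There are only countably many integer vectors and $p$
is very general, so $v(g_k)=\sum_i\phi_{ik}v(g_i)$ holds identically. This says that the
vector field $\partial_v$ of the one parameter subgroup $(v(g_k))_k$ is tangent to $X'$.

Let $\T\subset\Gm^l$ be the torus generated by these subgroups. It preserves $X'$, so that
$X'\cong\T\times Q$. A character which is trivial on $\T$ has no zeros or poles on any
model of $\Sigma$, and hence it is constant on $\Sigma$. So $\Sigma$ lies in one
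$\T$-orbit. In particular $\T$ contains the given $\Gm$, and $\dim Q\leq n-2$. Put
$K=\C(Q)$.

\textbf{Step 3:} We show that there is a $\Gm$-invariant prime divisor on the generic
fibre $\T_K$ which is either not a divisor on $X$, or is a component of $D$.

Sections of $m(K_S+B)$ give $\Gm$-invariant pluricanonical forms on $X$, whose poles on
$X$ lie in $D$. As $(Y,\Gamma_Y)$ is lc, these forms have at most logarithmic poles on
every model. If there is no divisor of the stated kind, then they are regular on $\T_K$,
and so they are $\T$-invariant. Their ratios then lie in $K$. This is impossible, as
$K_S+B$ is big and $\dim Q<\dim S$.

Let $F\in K[\T]$ be an equation for the union of the $A$-translates of such a divisor. We
choose $F$ once for each of the countably many possible tori $\T$, before choosing $p$.
The group $\Gm\times A$ preserves the Newton polytope of $F$, so it multiplies $F$ by
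elements of $K$. Hence $\partial\log F$ is an $A$-invariant function on $S$, for every
$\partial$ in the Lie algebra of $\T$.

\textbf{Step 4:} We show that $\partial\log F$ is small.

Let $\beta$ be the contraction of $\eta$ with $\partial$. It is the restriction of a
translation invariant form on $\Gm^l$, and it is regular away from $G$. The form
$(\partial\log F)\eta=d\log F\wedge\beta$ has at most simple poles. Suppose that it has a
pole along a prime divisor $P$ of $X$ which is not in $G$. Then $\ord_PF\neq0$ and
$\beta|_P\neq0$.

If $g$ is any eigenfunction of $\T$, then $d\log g\wedge\beta$ is a constant multiple of
$\eta$, and so it has no pole along $P$. Thus $\ord_Pg=0$. It follows that $\ord_P$ has a
centre on $\T_K$. As the $(n-1)$-form $\beta$ does not vanish on $P$, this centre is a
divisor, and it is a component of $F=0$. By the choice of $F$, $P$ is a component of $D$.
So the poles are bounded by $G+D_0$.

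\textbf{Step 5:} We finish the proof.

Suppose that all the functions $\partial\log F$ are constant on $C$. As $\Sigma$ lies in an
orbit, taking residues gives $v(F)=(\partial_v\log F)(p)$ for every $v$. As in Step 2, it
follows that $\partial_v\log F=v(F)$ identically. So $F$ is an eigenfunction of $\T$, that
is, a monomial. This is absurd, since $F$ has a zero on $\T_K$.
\end{proof}

\section{Bounds for Seshadri constants}

\begin{proposition}\label{p_cone}
Assume Theorem~\ref{C}$_j$ for $j<n$. In the situation of Proposition~\ref{p_gauss},
\[
1/\sigma(L)\leq(3n)^{4n}\max\big(d,\ m_{n-1}\kappa,\ m_1\cdots m_{n-1}/|A|\big).
\]
\end{proposition}
\begin{proof}
Put $\tau=1/\sigma_X$. Then $T\leq6n^2\max(d,6m_{n-1}\kappa,\tau)$. So we may assume that
$\tau\geq\max(d,6m_{n-1}\kappa)$, and then $T\leq6n^2\tau$.

Let $\lambda_j$ be the successive minima of $S_\infty$. Suppose that
$\sigma_X<\mu<\lambda_j-\lambda_{j-1}$, and let $Z$ be given by Lemma~\ref{l_min}. By part
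(2) of that lemma, $\sigma_X\geq\min(\mu,\sigma(S_\infty|_Z))$. So Lemma~\ref{l_Z} gives
$\tau\leq m_j(3\kappa+2n/\mu)$, and hence $\mu\tau\leq4nm_j$. It follows that
$(\lambda_j-\lambda_{j-1})\tau\leq4nm_j$ for all $j$, and so $\lambda_j\tau\leq5nm_j$. By
\eqref{e_AI} and Proposition~\ref{p_gauss},
\[
\frac{|A|}{(6n^2\tau)^{n-1}}\leq L^{n-1}\leq\frac{n!\,(5n)^{n-1}m_1\cdots m_{n-1}}{\tau^n}.
\]
Thus $\tau\leq(30n^4)^{n-1}m_1\cdots m_{n-1}/|A|$. As $1/\sigma(L)\leq6n^2\tau$, the result
follows.
\end{proof}

\begin{lemma}\label{l_C}
Theorems~\ref{A}$_{\leq n}$ and \ref{C}$_{<n}$ imply Theorem~\ref{C}$_n$.
\end{lemma}
\begin{proof}
Pass to a log resolution, add the exceptional divisors to the boundary, and replace each
coefficient one by $1-1/r$, for large $r$. We get a klt pair of log general type. The
ample log canonical divisor of its log canonical model is $\preceq P$ on a common
resolution. So we may assume that $P=K_S+B$ is ample.

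Then $L=q(K_S+B)$ defines a cone with $\kappa=1/q$. Apply Lemma~\ref{l_psef} on a log
resolution, taking for $M$ the strict transform of $D=q(B-\Delta_L)$. This gives
$D\preceq(u_n/q)L$. Since $u_1\cdots u_{n-1}\leq u_n/q$, Proposition~\ref{p_cone} gives
$1/\sigma(L)\leq\gamma_nu_n/q$.
\end{proof}

\section{Singular divisors of small degree}\label{s_D}

\begin{lemma}\label{l_D}
Theorems~\ref{A}$_{<n}$ and \ref{C}$_{<n}$ imply Theorem~\ref{D}$_n$.
\end{lemma}
\begin{proof}
Let $\e$ be the gap and $N$ the index. Write $\Cl(S,\Delta)$ as the sum of $\Z L$, with
$L$ ample, and a finite group. The finite group defines a Galois cover $\tilde S\to S$
with abelian group $A$, and $K_S+\Delta$ pulls back to $K_{\tilde S}+\tilde\Delta$ for an
orbifold structure $\tilde\Delta$. We keep the letters $L$, $E$ and $D'$ for the pullbacks.

Every orbifold divisor of $(S,\Delta)$ pulls back to a divisor linearly equivalent to an
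integral multiple of $L$. In particular $\tilde\Delta=\Delta_L$, and $E\sim wL$ for some
$w\in\N$. We get a cone $X$ over $\tilde S$, of dimension $n'=n+1$, with $\kappa=\e w$. On
$X$ the reduced divisor $E$ is cut out by a function $f$ of weight $w$. By hypothesis and
\eqref{e_const},
\[
N=qw|A|>u_{n-1}^2\qquad\text{and}\qquad 6m_{n-2}\kappa\leq w.
\]
Put $\tau=\max(w,1/\sigma_X)$ and $k=\tau/w$.

\textbf{Step 1:} We show that $k\leq\gamma_n$.

Let $V$ be the normalisation of a component of $E\subset\tilde S$, with its boundary $B_V$
given by adjunction. By \eqref{e_up} and Lemma~\ref{l_div}, it is enough to show that
$1/\sigma(L|_V)\leq\gamma_nw$.

Suppose that $\lfloor B_V\rfloor$ has a component $P$. Then $P/u_{n-1}\preceq K_V+B_V$, by
Lemma~\ref{l_psef} on a log resolution. By Theorem~\ref{C}$_{n-1}$, applied to the
normalisation of $P$, and Lemma~\ref{l_div}, we get $\sigma(K_V+B_V)\geq1/m_{n-1}$. Hence
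$1/\sigma(L|_V)\leq m_{n-1}\kappa\leq\gamma_{n-1}w$.

Otherwise $(\tilde S,\tilde\Delta+E)$ is plt in codimension two. As $E$ is ample, it is
irreducible, and $A$ acts faithfully on it. The divisor $L|_V$ is an orbifold divisor for
the different $\Delta_V$ of $\tilde\Delta$, and $K_V+\Delta_V$ is linearly equivalent to an
integral multiple of $L|_V$. So $\Delta_V=\Delta_{L|_V}$. We may therefore apply
Proposition~\ref{p_cone} to $(V,B_V)$ and $L|_V$, with $d=w$. As
\[
m_1\cdots m_{n-1}/|A|=wq\,m_1\cdots m_{n-1}/N\leq\gamma_1\cdots\gamma_{n-1}w,
\]
we get $1/\sigma(L|_V)\leq\gamma_nw$.

\textbf{Step 2:} We bound the cost of a centre in terms of $w$.

Let $\lambda_0,\dots,\lambda_n$ be the successive minima of $S_\infty$ on $\bar X$. Fix
$1\leq j\leq n-1$ and $0<\mu<\lambda_j-\lambda_{j-1}$. Let $Z$, $G$ and $s<n'/\mu$ be given
by Lemma~\ref{l_min}. We claim that
\begin{equation}\label{e_cost}
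\kappa+s\geq w/u_{j-1},\qquad\text{and}\qquad \kappa+s\geq w\ \text{ if $f$ is constant on $Z$.}
\end{equation}

Choose $U$ as in \S4, so that $f$ is a morphism from $U$ to $\PP^1$. Let $F_U$ be a
general fibre, or zero if $f$ is constant. Then $F_U\preceq w\Lambda$. Replace
$(\theta,\Gamma,\kappa)$ by $(f^q\theta,\Gamma-E,\kappa-w)$. This replaces $\Xi$ by
$\Xi'=\Xi-\Div f$, and $B_U$ by a boundary $B'_U$. Lemma~\ref{l_sub} gives
\[
\nu_*(K_U+B_U')\preceq(\kappa-w+s)\nu_*\Lambda.
\]
The divisor $\Xi'+(1-\e)\Div f=\Xi_Y-\e\, h^*E|_U$ has coefficients at most one, and $f$
has poles only along $\Lambda$. So this divisor is at most $B'_U+(1-\e)(f)_0$, where
$(f)_0\sim F_U$ is the divisor of zeros. Hence $K_U+B'_U+(1-\e)F_U$ is pseudo-effective.

If $f$ is constant, this proves the claim. Otherwise we apply the second part of
Lemma~\ref{l_psef} to the reduced triple $(U,B_U'+F_U,F_U)$. We find that
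$K_U+B'_U+(1-1/u_{j-1})F_U$ is pseudo-effective, and the claim follows.

\textbf{Step 3:} We bound $\lambda_0,\dots,\lambda_{n-1}$.

Put $\rho_0=1$, $\rho_{n-1}=\max(m_{n-2},k)$, and
\[
\rho_j=\max(m_{j-1},\min(m_j,k))\qquad(1\leq j\leq n-2).
\]
Thus $\rho_1,\dots,\rho_{n-1}$ are the numbers $k,m_0,\dots,m_{n-2}$ in increasing order,
with the smallest left out. We claim that $\mu\tau\leq4n'\rho_j$.

If $\tau=w$, this follows from \eqref{e_cost}. So assume that $\tau=1/\sigma_X>w$ and that
$\mu\tau>1$.

Suppose that $f$ is constant on $Z$. Then \eqref{e_cost} gives $\mu\tau\leq2n'k$. If
$j\leq n-2$, then we also have $\mu\tau\leq4n'm_j$, as in the proof of
Proposition~\ref{p_cone}.

Suppose that $f$ is not constant on $Z$. Let $x\in Z$ be very general, let $F_x$ be the
closure of the fibre of $f$ through $x$, and let $Z'$ be the component of $Z\cap F_x$
through $x$. A curve through $x$ is not contained in $Z$, or is not contained in
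$F_x\sim wS_\infty$, or is contained in $Z'$. So
\[
\sigma_X\geq\min\big(\mu,\ 1/w,\ \sigma(S_\infty|_{Z'})\big).
\]
The first two terms exceed $\sigma_X$. Hence $j\geq2$ and
$\sigma_X\geq\sigma(S_\infty|_{Z'})$. The divisor $G+F_x-E$ shows that $Z'$ has cost $s$,
since $E\leq\Gamma$ and $E$ does not meet $Z'\cap X$. Lemma~\ref{l_Z} gives
$\tau\leq m_{j-1}(3\kappa+2s)$, and so $\mu\tau\leq4n'm_{j-1}$. This proves the claim.

Write $-(K_{\tilde S}+\tilde\Delta)\sim aL$, so that $a\geq w-\kappa$. The last statement
of Proposition~\ref{p_gauss} gives $\sigma_X\leq2n'/a$, and so $\lambda_0\tau\leq3n'$.
Summing the differences, we get
\[
\lambda_j\tau\leq4n'^2\rho_j\qquad(0\leq j\leq n-1).
\]

\textbf{Step 4:} We show that $\lambda_n$ is large.

Apply Proposition~\ref{p_gauss} with $d=2w$, so that $T\leq6n'^2\tau$. With \eqref{e_AI}
and Step 3 this gives
\[
\frac1{\lambda_n}\leq n'!\,(24n'^4)^n\,\frac{k\,m_0\cdots m_{n-2}}{|A|}.
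\]
Now $qw|A|>u_{n-1}^2$ and $qu_0\cdots u_{n-2}\leq u_{n-1}$. By Step 1 and \eqref{e_const},
\[
\frac{n'^2}{w\lambda_n}\leq\frac{(2n+2)^{5n+5}\gamma_1\cdots\gamma_n}{u_{n-1}}
<\frac1{8nu_{n-2}}.
\]

\textbf{Step 5:} We descend to $S$.

Pick rational numbers $t>n'/\lambda_n$ and $\alpha$ such that
$n't/w<\alpha<1/(8nu_{n-2})$. For some $l$ there is a function $g$ on $X$, of degree at
most $lt$, which vanishes to order at least $ln'$ at a smooth point. Let $g_0$ be its
homogeneous part of highest degree. Using the $\Gm$-action and semicontinuity,
$(X,\frac1l\Div g_0)$ is not klt at the vertex. As $t<a$, and a cone over a klt log Fano
pair is klt, $(\tilde S,\tilde\Delta+\frac1l\Div g_0)$ is not klt.

So the alpha invariant of the log Fano pair $(\tilde S,\tilde\Delta)$ is at most $t/a$. By
\cite[Theorem A]{BJ}, its stability threshold is at most $n't/a<1$. By Zhuang's theorem
\cite[1.2]{Zh}, a stability threshold less than one is the infimum, over $A$-invariant
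prime divisors $P$ over $\tilde S$, of the log discrepancy of $P$ divided by the expected
order of vanishing of $aL$ along $P$. So for some invariant $P$ there is a divisor
$0\leq\tilde G\sim_\Q\alpha wL$ whose order along $P$ exceeds the log discrepancy of $P$.

The sections which vanish to at least a given order along $P$ form a representation of the
abelian group $A$. So we may choose $\tilde G$ invariant. It is then the pullback of the
required divisor $G$.
\end{proof}

\section{Numerically trivial log pairs}

\begin{lemma}\label{l_B}
Theorem~\ref{B}$_1$ holds. For $n\geq2$, Theorems~\ref{A}$_{<n}$, \ref{B}$_{n-1}$ and
\ref{D}$_n$ imply Theorem~\ref{B}$_n$.
\end{lemma}
\begin{proof}
Put $u=u_{n-1}$, and suppose that
\begin{equation}\label{e_bad}
N(1-u\e)>u^2.
\end{equation}
Then $\e<1/u$ and $N>u^2$. Note that \eqref{e_bad} persists if $N$ increases or $\e$
decreases.

In the reduced case $M=E/r_E$ for a prime divisor $E$. Replacing $r_E$ by $1$ does not
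change $N$, and it divides $\e$ by $r_E$. So in this case we may assume that $M=E$ and
$B=\Delta+E+D'/q$.

Suppose that $n=1$. Then $S=\PP^1$ and $\deg(B-E)=1+\e$. So $\Delta$ consists of two points
of order two, and $N=4q$, or of at most one point, of order $r$, and $N=qr$. As $N>q^2$,
we are in the second case. The divisor $B-E$ has a second point, so that
$\e\geq1/q-1/r$. This contradicts \eqref{e_bad}.

Now suppose that $n\geq2$, and put $v=u_{n-2}$, so that $u=v(v+1)$.

\textbf{Step 1:} We reduce to the case that $\dim S=n$, $M=E$ and $E-D'$ is nef.

Suppose that $\dim S=n$ and that $D'$ has larger degree than $E$. Then
$K_S+B\equiv\e'D'$, where $\e'<\e$. The triple $(E^\nu,B_E,D'|_{E^\nu})$ has gap $\e'$. By
Lemmas~\ref{l_red}(2) and \ref{l_adj}(2), its index is at least $q\,\iota(D')>N$. By
Lemma~\ref{l_red}(3) we get a Fano triple of dimension $n-1$ which satisfies
\eqref{e_bad}.

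So suppose that $\dim S=n-1$. We may replace $M$ by $D$. Let $S^*$ be the projective cone
over $S$ with respect to the ample $\Q$-divisor $D$, and let $E$ be the section at
infinity. If $D$ has coefficient $j/r_P$ along $P$, give the cone over $P$ the orbifold
order $\gcd(j,r_P)$. This defines an orbifold structure $\Delta^*$, whose different on
$E\cong S$ is $\Delta$, and
\[
\Cl(S^*,\Delta^*)/\Z E\cong\Cl(S,\Delta)/\Z D.
\]
Let $f$ be the function of weight one which defines $D$, and let $D'\sim E$ be the closure
of $\{f=1\}$. Put $B^*=\Delta^*+E+D'/q$. Then $K_{S^*}+B^*\equiv\e E$.

Adjunction to $E$ gives $(S,B)$, so $(S^*,B^*)$ is lc near $E$. It is lc on the affine
cone as well, since $(S,\Delta)$ is a klt log Fano pair and $D'$ is a general fibre of
$f$, up to the $\Gm$-action. By Lemma~\ref{l_red}(2), $(S^*,B^*,E)$ is a Fano triple. It
has the same gap and index as $(S,B,D)$.

\textbf{Step 2:} We construct a link.

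By a \emph{link} we mean a birational map $S\dashrightarrow S''$, together with prime
divisors $Z\neq E$ on $S$ and $F$ on $S''$, such that:
\begin{itemize}
\item $S''$ is $\Q$-factorial, of Fano type and of Picard number one,
\item $S\setminus Z\dashrightarrow S''\setminus F$ is an isomorphism in codimension one,
\item $(S'',B'')$ is lc, where $B''$ agrees with $B$ away from $F$ and $\mult_FB''=1$, and
\item $K_{S''}+B''\equiv\e_1E$, where $\e<\e_1<1/(4nv)$.
\end{itemize}

Suppose that $0\leq G\equiv\alpha E$, that $(S,\Delta+G)$ is not klt, and that
$\e+\alpha<1/(4nv)$. We claim that there is a link with $\e_1\leq\e+\alpha$.

The divisors $B_t=B-(\e+t\alpha)E+tG$ satisfy $K_S+B_t\equiv0$. The pair $(S,B_0)$ is klt
and $(S,B_1)$ is not. Pick $t\in(0,1]$ such that $(S,B_t)$ is lc but not klt, and put
$s=\e+t\alpha$. Let $F$ be a non-klt place. As $\mult_EG\leq\alpha$, we have $F\neq E$.

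Let $S'\to S$ extract only $F$; it is the identity if $F$ lies on $S$. Using $B_{t'}$, for
$t'$ slightly less than $t$, we see that $S'$ exists and is of Fano type. Run a $(-F)$-MMP.
It ends with a Mori fibre space $S''$ on which $F$ is relatively ample. Let $B''$ be the
transform of $B$, with the coefficient of $F$ set to one. Both $B_0$ and $B_t$ transform
crepantly. Hence
\[
K_{S''}+B''\equiv\e E+bF\equiv sE-G'',
\]
where $b>0$ and $G''\geq0$. Moreover $(S'',B''-sE)$ is lc, and $(S'',B''-\e E)$ is klt
away from $F$. It follows that $E$ is relatively ample, and that
$K_{S''}+B''\equiv\e_1E$ on the general fibre, for some $\e<\e_1\leq s$.

We check that $(S'',B'')$ is lc. Away from $F$ this follows from Lemma~\ref{l_red}(1), as
$\e<1/u$. Near $F$ it follows from inversion of adjunction and Lemma~\ref{l_red}(1),
applied to the reduced triple of dimension $n-1$ on $F^\nu$, as $s<1/(4nv)$.

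On the general fibre, the pair defined by $B''-\e_1E$ is not klt, and $\e_1<1/v$. By
Lemma~\ref{l_red}(2), the fibre has dimension $n$. So $S''$ has Picard number one. If $F$
is exceptional over $S$, then the MMP contracts exactly one divisor $Z$. Otherwise
$S''=S$, and we take $Z=F$. This proves the claim.

By Theorem~\ref{D}$_n$, and as $\e<1/u<1/(8nv)$, there is at least one link.

\textbf{Step 3:} We bound the indices of a link.

Give $S''$ the orbifold structure which agrees with $\Delta$ away from $F$ and has
$r_F=1$. On $S''$ put
\[
N_1=q\,\iota(E),\qquad N_2=q\,\iota(F),\qquad e=\iota\big(q(K_{S''}+B'')\big)\in\N.
\]
Then $K_{S''}+B''\equiv\e_1E\equiv\e_2F$, where $\e_i=e/N_i$. Neither $B''-\e_1E$ nor
$B''-\e_2F$ defines a klt pair. So by Lemma~\ref{l_red}(2),
\begin{equation}\label{e_lower}
\e_1\geq1/u\qquad\text{and}\qquad\e_2\geq1/u.
\end{equation}

The triple $(F^\nu,B''_F,E|_{F^\nu})$ is reduced, of dimension $n-1$, with gap
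$\e_1<1/(4nv)$. By Lemmas~\ref{l_red}(2) and \ref{l_adj}(2), its index is at least $N_1$.
By Lemma~\ref{l_red}(3,4) and Theorem~\ref{B}$_{n-1}$, we have $N_1(1-v\e_1)\leq v^2$.
Hence $N_1\leq\frac87v^2$. Exchanging $E$ and $F$, we see that either
$N_2\leq\frac87v^2$, or $\e_2\geq1/(4nv)$, that is, $N_2\leq4nve$.

We conclude that
\begin{equation}\label{e_prod}
N_1N_2\leq eu^2.
\end{equation}
Indeed, if $e=1$, this follows from \eqref{e_lower}. If $e\geq2$, then $N_1N_2$ is at most
$(8/7)^2v^4<2u^2$, or at most $5nv^3e<eu^2$.

\textbf{Step 4:} We choose an optimal link.

As $\e_1=e/N_1<1$ and $N_1$ is bounded, there is a link for which $\e_1$ is minimal. The
orbifold class groups of $S\setminus Z$ and $S''\setminus F$ are the same. Their orders are
$\iota(Z/r_Z)$, computed on $S$, and $\iota(F)$, computed on $S''$. So on $S$ we have
\[
Z/r_Z\equiv(N_2/N)E.
\]
The pair $(S,\Delta+Z/r_Z)$ is not klt. If $\e+N_2/N<\e_1$, then Step 2, with $G=Z/r_Z$,
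gives a link with a smaller value of $\e_1$. Therefore $N(\e_1-\e)\leq N_2$. By
\eqref{e_lower} and \eqref{e_prod},
\[
N(1-u\e)\leq N\Big(1-\frac{\e}{\e_1}\Big)\leq\frac{N_2}{\e_1}=\frac{N_1N_2}e\leq u^2.
\]
This contradicts \eqref{e_bad}.
\end{proof}

\begin{lemma}\label{l_A}
Theorems~\ref{A}$_{n-1}$ and \ref{B}$_n$ imply Theorem~\ref{A}$_n$.
\end{lemma}
\begin{proof}
Suppose that a triple of level at most $n$ has gap $\e<1/u_n$. By
Lemma~\ref{l_red}(3,4), we may assume that it is Fano, and that the support of $M$ is
irreducible if the triple is reduced. Its level is $n$, by Theorem~\ref{A}$_{n-1}$. By
\eqref{e_int}, $N\geq1/\e$. So Theorem~\ref{B}$_n$ gives $1/\e-u_{n-1}\leq u_{n-1}^2$, that
is, $\e\geq1/u_n$, a contradiction.
\end{proof}

This completes the induction.

\section{Proof of Theorems}

\begin{proof}[Proof of Theorem~\ref{t_gap}]
We have seen that $c_n$ is a threshold, so it is enough to prove the second statement. Let
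$c=\lct(X,\Delta;M)$, and suppose that $pc_n<c<p/q$. As $c>0$, no non-klt centre of
$(X,\Delta)$ lies in $M$. So after a dlt modification we may assume that $X$ is
$\Q$-factorial.

Write $\Delta=\Delta_1+D_1/q$, where $\Delta_1$ is an orbifold structure and $D_1\geq0$ is
an orbifold divisor. Put
\[
D=D_1+pM,\qquad B=\Delta_1+D/q,\qquad t=1/q-c/p<1/u_n.
\]
Then $(X,B,D)$ is a triple of level at most $n+1$, and $B-tD\leq\Delta+cM$. By
Lemma~\ref{l_red}(1), $(X,B)$ is lc. But $B=\Delta+(p/q)M$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_den}]
Let $c=\lct(X,\Delta;M)$, and put $\e=1/q-c<1/u_{n-1}$. Apply Lemma~\ref{l_local} to the
triple $(X,\Delta+M/q,M)$, and then apply Lemma~\ref{l_red}(3). We get a Fano triple with
gap $\e$, of dimension at most $n-1$. By Theorem~\ref{A}$_{n-1}$, its dimension is $n-1$.
Its index $N$ is a multiple of $q$, and $N\e$ is an integer by \eqref{e_int}. So $Nc$ is an
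integer. Finally $c-c_{n-1}=1/u_{n-1}-\e$, so that the required inequality is
Theorem~\ref{B}$_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_cy}]
Suppose that $E$ has log discrepancy $\e<1/u_n$. Let $(X',\Delta')$ be a $\Q$-factorial
crepant model on which $E$ is a divisor and which extracts no other divisor. Then
$(X',\Delta'+\e E,E)$ is a reduced triple of dimension $n$ with gap $\e$. This contradicts
Theorem~\ref{A}$_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c_all}]
Here $q$ is arbitrary. Let $q'$ be the least multiple of $q$ which is at least $10^{40}$.
Then $q'+1\leq q+10^{40}$ and $I_q\subset I_{q'}$. The sequence $u_n$ attached to $q'$
satisfies $u_n<(q'+1)^{2^n}$. Now apply Theorem~\ref{t_gap} to $q'$.
\end{proof}

\end{document}
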